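\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sing}{Sing}
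\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\title{Foliations with nef anticanonical bundle\\ on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a decomposition theorem for regular foliations with nef anticanonical bundle on compact K\"ahler manifolds. The universal cover splits as $R\times W\times\CC^k\times Z$, where $R$ is rationally connected, $W$ is compact with trivial canonical bundle, and the leaves are the fibres of the projection to $Z$. This extends the theorem of Druel, Pereira, Pym and Touzet on numerically flat foliations. We obtain the same conclusion, including regularity, for a possibly singular foliation whose anticanonical bundle is only pseudoeffective, provided that the closure of one leaf avoids the singular set and that a klt condition holds along this closure. Here klt cannot be weakened to log canonical.
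\end{abstract}

\section{Introduction}

This paper concerns holomorphic foliations $\cF$ on a compact K\"ahler manifold $X$ for which the anticanonical bundle $-K_\cF=\det T_\cF$ is semipositive in a weak sense. We show that such a foliation is tangent to a factor of the universal cover of $X$, and we determine this factor.

\subsection{Foliations with nef anticanonical bundle}

Druel, Pereira, Pym and Touzet \cite[Theorem 1.1]{DPPT}, extending \cite{PeT13}, described the regular foliations whose tangent bundle is numerically flat. They showed that $T_\cF$ is then hermitian flat with torsion determinant, that it has an involutive complement, and that $\cF$ comes from a Euclidean factor of the universal cover. They also treated regular foliations of dimension two with $c_1(T_\cF)=0$ on projective manifolds \cite[Theorem 1.2]{DPPT}.

Numerical flatness requires both $T_\cF$ and its dual to be nef. A much weaker requirement is that the line bundle $-K_\cF$ be nef. On projective manifolds this was studied by Druel \cite{Dru17,Dru19} and by Ou \cite{Ou21}. Ou proved that such a foliation, if it is regular or has a compact leaf, is the pull-back of a foliation with zero first Chern class under a locally trivial fibration with rationally connected fibres. The case $T_\cF=T_X$ is the structure theorem of Cao--H\"oring \cite{CH19}, which Matsumura--Wang--Wu--Zhang \cite{MWWZ} extended to K\"ahler manifolds. Our first result gives the full decomposition, in every dimension and without projectivity.

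\begin{theorem}\label{thm:nef}
Let $X$ be a compact K\"ahler manifold, and let $\cF$ be a regular foliation on $X$ such that $-K_\cF$ is nef.
\begin{enumerate}
\item There are a locally constant fibration $f\colon X\to Y$ onto a compact K\"ahler manifold, with rationally connected fibre $R$, and a regular foliation $\cF_Y$ on $Y$ with torsion canonical bundle, such that $\cF=f^{-1}\cF_Y$.
\item Some finite \'etale cover of $Y$ is a product $W\times Y'$, with $W$ simply connected and $K_W$ trivial, on which $T_{\cF_Y}$ lifts to $T_W\boxplus T_{\cF'}$. Here $\cF'$ is a regular foliation on $Y'$ with hermitian flat tangent bundle.
\item We have $T_X=T_\cF\oplus T_\cG$ for some foliation $\cG$.
\item The universal cover of $X$ is a product $R\times W\times\CC^k\times Z$, on which $T_\cF$ lifts to the tangent bundle of $R\times W\times \CC^k$ and $T_\cG$ lifts to that of $Z$.
\end{enumerate}
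\end{theorem}

If $T_\cF$ is numerically flat, then $R$ and $W$ are points, and we recover the first three assertions of \cite[Theorem 1.1]{DPPT}. In general, the fourth assertion of that theorem describes the leaf closures of $\cF'$. The special case $c_1(T_\cF)=0$ of Theorem~\ref{thm:nef} contains Conjectures 3.19 and 3.20 of \cite{DPPT}.

\subsection{Positivity along a single leaf}

Our main result, proved in Section~\ref{sec:end}, requires neither regularity nor nefness on the whole of $X$. By an \emph{invariant compact set} of $\cF$ we mean a nonempty compact subset of $X\setminus\Sing\cF$ which is a union of leaves. Such a set exists exactly when the closure of some leaf avoids $\Sing \cF$. Fix a K\"ahler form $\gamma$.

\begin{definition}\label{def:CY}
A foliation $\cF$ is \emph{of Calabi--Yau type along} an invariant compact set $\Lambda$ if there is $\delta>0$ with the following property. For every $\eps>0$, the bundle $-K_\cF$ has a singular hermitian metric $e^{-\chi}$ on $X$, with curvature at least $-\eps\gamma$, such that $e^{-(1+\delta)\chi}$ is locally integrable at every point of $\Lambda$.
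\end{definition}

The choice of $\gamma$ is irrelevant. The condition holds in each of the following situations:
\begin{itemize}
\item $-K_\cF$ is nef;
\item $-(K_\cF+\Delta)$ is nef, where $\Delta$ is an effective $\mathbb R$-divisor and $(X,\Delta)$ is klt near $\Lambda$;
\item $-K_\cF$ is pseudoeffective and its non-nef locus is disjoint from $\Lambda$.
\end{itemize}
In the last case one takes metrics with minimal singularities. Their Lelong numbers vanish on $\Lambda$, so Skoda's integrability theorem applies.

\begin{theorem}\label{thm:main}
Let $\cF$ be a possibly singular foliation on a compact K\"ahler manifold. If $\cF$ is of Calabi--Yau type along some invariant compact set, then $\cF$ is regular and all the conclusions of Theorem~\ref{thm:nef} hold.
\end{theorem}

The statement becomes false if one allows $\delta=0$, or log canonical pairs; see Section~\ref{sec:examples}. For fibrations of projective manifolds, hypotheses of this kind appear in the work of Campana--Cao--Matsumura \cite{CCM21} and Ejiri--Iwai--Matsumura \cite{EIM23}.

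\subsection{Rationally connected leaves and leafwise jets}

The central step, carried out in Section~\ref{sec:RC}, is the following case of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:RC}
Let $\cH$ be a foliation on a compact K\"ahler manifold $X$, induced by a meromorphic fibration with rationally connected general fibre. If $\cH$ is of Calabi--Yau type along some invariant compact set, then $\cH$ is induced by a locally constant fibration onto a compact K\"ahler manifold.
\end{theorem}

As in \cite{Cao19,CH19,CCM21,Ou21,MWWZ}, the aim is to show that certain direct images are numerically flat. Non-reduced fibres are the main obstacle, since the ramified covers that remove them in the projective case are not available. We get around this by taking the saturation of the direct images in a sheaf of jets along the leaves. Every estimate near a degenerate fibre then takes place on a single plaque, and multiplicities play no role.

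In Section~\ref{sec:part} we find a subfoliation $\cH\subseteq\cF$ to which Theorem~\ref{thm:RC} applies and which carries all of $c_1(T_\cF)$. In Section~\ref{sec:zero} we decompose the quotient foliation, starting from the construction of an invariant transverse measure.

\subsection{Foliations with nef tangent bundle}

As an application, we obtain the foliated form of the structure theorem of Demailly--Peternell--Schneider \cite{DPS94}.

\begin{corollary}\label{cor:nefT}
Let $\cF$ be a regular foliation with nef tangent bundle on a compact K\"ahler manifold $X$. Then there is a locally constant fibration $f\colon X\to Y$, whose fibre is a Fano manifold with nef tangent bundle, such that $\cF=f^{-1}\cF_Y$ with $T_{\cF_Y}$ hermitian flat. Moreover $T_\cF\cong T_{X/Y}\oplus f^*T_{\cF_Y}$.
\end{corollary}

\section{Conventions and background results}

Theorems~\ref{thm:alg} and \ref{thm:flat} below are quoted from recent preprints.

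\subsection{Conventions}

Manifolds are connected, and line bundles are written additively. For foliations we follow \cite[Section 2]{DPPT}; in particular $K_\cF=K_X+\det N_\cF$. A \emph{chart} of a foliation is a coordinate polydisc $(z,w)$ in its regular locus in which the plaques are the level sets of $w$.

We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. A \emph{weight} on a $\QQ$-line bundle is the collection $\varphi$ of local potentials of a metric $e^{-\varphi}$. Weights are always quasi-plurisubharmonic. A weight with $dd^c\varphi\ge-c\gamma$ extends, with the same inequality, across any proper analytic subset near which it is locally bounded above. It also extends across any analytic subset of codimension at least two.

A fibration $X\to Y$ with fibre $R$ is \emph{locally constant} if it is the quotient of $R\times\widetilde Y\to\widetilde Y$ by a diagonal action of $\pi_1(Y)$. A rationally connected compact K\"ahler manifold is projective and simply connected, and has no nonzero holomorphic forms of positive degree.

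\subsection{Foliations}

In this subsection $\cF$ is a foliation of codimension $q$ on a compact K\"ahler manifold $X$.

\begin{theorem}[{\cite[Theorem 1.4]{Ou25}, \cite[Corollary 1.5]{CP25}}]\label{thm:alg}\leavevmode
\begin{enumerate}
\item If $\mu_{\min}(T_\cF)>0$ with respect to a K\"ahler class, then $\cF$ is induced by a meromorphic fibration with rationally connected general fibre.
\item If $\cF$ is regular and $\cO_{\PP(T_\cF^*)}(1)$ is not pseudoeffective, then $\cF$ is induced by a meromorphic fibration.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{Per01}]\label{thm:stability}
If $\cF$ is regular and has a compact leaf with finite holonomy, then all its leaves are compact with finite holonomy.
\end{theorem}

A positive current is \emph{directed} by $\cF$ if it is locally of the form $i^{q^2}\mu\,\theta\wedge\bar\theta$, where $\theta$ generates $\det N_\cF^*$ and $\mu$ is a locally finite positive measure. An invariant transverse measure defines a closed directed current.

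\begin{theorem}[{\cite[Lemma 3.11 and Proposition 3.18]{DPPT}}]\label{thm:DPPT}
Suppose that $c_1(T_\cF)=0$ and that $\cF$ directs a nonzero closed positive current on $X$. Then $\cF$ is regular, $K_\cF$ is torsion, and $T_X=T_\cF\oplus T_\cG$ for some foliation $\cG$.
\end{theorem}

\subsection{Bergman kernels}

\begin{theorem}[\cite{BP10,PT18,HPS18}]\label{thm:BP}
Let $p\colon M\to S$ be a projective submersion with connected fibres $M_y$, and let $\beta$ be a smooth closed real $(1,1)$-form on $S$. Let $L$ be a line bundle on $M$ with a weight $\varphi$ such that $dd^c\varphi\ge-p^*\beta$.
\begin{enumerate}
\item For $m\ge1$ and $x\in M_y$, put
\[
b(x)=\sup\Big\{\log|s(x)|^2 : s\in H^0(M_y,mK_{M_y}+L),\ \int_{M_y}|s|^{2/m}e^{-\varphi/m}\le1\Big\}.
\]
Suppose that almost every fibre carries a nonzero $s$ with finite integral. Then $b$ agrees on almost every fibre with a weight on $mK_{M/S}+L$, the \emph{Bergman weight}, which satisfies $dd^cb\ge-p^*\beta$.
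\item Suppose that $e^{-\varphi}$ is locally integrable on almost every fibre, and that $\cE=p_*(K_{M/S}+L)$ is locally free. Then $\int_{M_y}|s|^2e^{-\varphi}$ agrees almost everywhere with a singular hermitian metric on $\cE$ such that $dd^c\log|\xi|^2\ge-\beta$ for all nonzero local sections $\xi$ of $\cE^*$.
\end{enumerate}
\end{theorem}

The references treat $\beta=0$. Adding a function of $y$ to $\varphi$ adds the same function to $b$ and to $\log|\xi|^2$, so the general case follows by taking local potentials of $\beta$. For the same reason, $L$ may be twisted by a $\QQ$-line bundle pulled back from $S$.

\begin{remark}\label{rem:mean}
Suppose that $\varphi\le c$ on a coordinate unit polydisc in a fibre. The mean value inequality for $|s|^{2/m}$ then bounds $b$ from above on the polydisc of radius $1/2$, in terms of $c$, $m$ and the dimension only.
\end{remark}

\subsection{Numerically flat bundles}

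Let $\cV$ be a reflexive sheaf of rank $r$ on a compact K\"ahler manifold $(X,\gamma)$, and let $C$ be a $\QQ$-line bundle with a smooth weight $c$. We say that $\cV\langle-C\rangle$ is \emph{pseudoeffective} if, for each $\eps>0$, the sheaf $\cV$ has a singular hermitian metric on its locally free locus such that
\[
dd^c\log|\xi|^2\ge dd^cc-\eps\gamma
\]
for all nonzero local sections $\xi$ of $\cV^*$. In that case $\det\cV-rC$ is pseudoeffective; see \cite{PT18,HPS18}.

\begin{theorem}[{\cite[Theorem A.1]{MWWZ}; see also \cite{Wu22,CDM26}}]\label{thm:flat}
A pseudoeffective reflexive sheaf on $X$ with zero first Chern class is locally free and numerically flat.
\end{theorem}

\begin{theorem}[{\cite[Section 3]{Sim92}, \cite[Theorem 1.18]{DPS94}}]\label{thm:Simpson}
Numerically flat bundles on $X$ carry canonical flat holomorphic connections. These are compatible with tensor products, and every morphism between numerically flat bundles is parallel.
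\end{theorem}

\section{The rationally connected part}\label{sec:part}

\subsection{The family of leaves}\label{sec:family}

Let $\cH$ be a foliation of dimension $d\ge1$ on a compact K\"ahler manifold $X$, induced by a meromorphic fibration $f\colon X\dashrightarrow Y$ with rationally connected general fibre. We may take $Y$ to be a compact K\"ahler manifold. We use the following notation.
\begin{itemize}
\item $\Gamma$ is a K\"ahler desingularization of the graph of $f$, with projections $\pi\colon\Gamma\to X$ and $g\colon\Gamma\to Y$, such that $\pi$ is an isomorphism over the domain of $f$.
\item $U\subseteq X$ is the open set where $f$ is holomorphic and $\cH$ is regular. Its complement has codimension at least two. We also view $U$ as a subset of $\Gamma$.
\item $Y^\circ\subseteq Y$ is a dense Zariski open set over which $g$ is smooth and every fibre $\Gamma_y$ meets $U$.
\end{itemize}

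The first lemma is a variant of the projectivity criterion of Claudon--H\"oring \cite{ClH24}.

\begin{lemma}\label{lem:A}
There are a K\"ahler form $\gamma$ on $X$, a smooth closed real $(1,1)$-form $\beta$ on $Y$, and a line bundle $A$ on $\Gamma$ with a smooth weight $a$, such that
\begin{equation}\label{eq:a}
dd^ca=\pi^*\gamma-g^*\beta.
\end{equation}
\end{lemma}

\begin{proof}
Choose a rational class $\alpha=[\gamma+\sigma+\bar\sigma]$ on $X$, with $\gamma$ K\"ahler and $\sigma$ a holomorphic two-form. The general fibre of $g$ has no holomorphic forms of degree one or two, so $\pi^*\sigma=g^*\tau$ for a holomorphic two-form $\tau$ on $Y$. The number $v=\int_{\Gamma_y}\pi^*\alpha^d=\int_{\Gamma_y}\pi^*\gamma^d$ is positive and rational. By the projection formula, the rational class
\[
\alpha'=\frac{g_*\pi^*\alpha^{d+1}}{(d+1)v}
\]
has the form $[\beta+\tau+\bar\tau]$ with $\beta$ of type $(1,1)$. Thus $\pi^*\alpha-g^*\alpha'=[\pi^*\gamma-g^*\beta]$ is rational and of type $(1,1)$. After scaling, the Lefschetz $(1,1)$-theorem and the $\partial\bar\partial$-lemma provide $A$ and $a$.
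\end{proof}

Applied to $\Gamma$ in place of $X$, the lemma shows that $g$ is projective. We are free to multiply $(A,a,\gamma,\beta)$ by a positive integer. Since $A$ is nef and big on $\Gamma_y$, by semicontinuity we may assume that $H^0(\Gamma_y,A)\ne0$ for all $y\in Y^\circ$.

\begin{lemma}\label{lem:avoid}
Let $\cF$ be a foliation containing $\cH$, and let $\Lambda$ be an invariant compact set of $\cF$. If a closed analytic subset $\Sigma\subset X$ is disjoint from $\Lambda$, then it is disjoint from $\pi(\Gamma_y)$ for general $y$.
\end{lemma}

\begin{proof}
As $g(\pi^{-1}\Sigma)$ is analytic, it is enough to find one such $y$. Choose $y_j\in Y^\circ$ so that the subvarieties $Q_j=\pi(\Gamma_{y_j})$ contain points converging to a point of $\Lambda$. After extraction, the $Q_j$ converge in the Hausdorff topology to a connected compact set $Q$ that meets $\Lambda$.

Take a chart $(z,w)$ of $\cF$ centred at a point $x\in Q\cap\Lambda$. Since $Q_j$ is generically tangent to $\cF$, the map $w$ is constant on each irreducible component of the intersection of $Q_j$ with the chart. The $Q_j$ all have the same volume. By Lelong's lower bound for the volume, the number of these components that meet a smaller chart is bounded independently of $j$. Hence $w$ takes finitely many values on $Q$ near $x$, and a neighbourhood of $x$ in $Q$ lies in the plaque through $x$.

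So $Q\cap\Lambda$ is open and closed in $Q$. It follows that $Q\subseteq\Lambda$, and $Q_j$ misses $\Sigma$ for large $j$.
\end{proof}

\subsection{The positive part of the tangent sheaf}

For projective manifolds and nef $-K_\cF$, the counterpart of the next statement is a step in \cite{Ou21}.

\begin{proposition}\label{prop:part}
Let $\cF$ be of Calabi--Yau type along an invariant compact set $\Lambda$. Fix any K\"ahler class, and let $T_\cH\subseteq T_\cF$ be the part of positive slope in the Harder--Narasimhan filtration. Then $c_1(T_\cH)=c_1(T_\cF)$. If $T_\cH\neq0$, it is the tangent sheaf of a foliation $\cH$ satisfying the hypotheses of Theorem~\ref{thm:RC}.
\end{proposition}

\begin{proof}
A pseudoeffective class of nonpositive degree is zero. This settles the case $T_\cH=0$, because $-K_\cF$ is pseudoeffective.

Assume $T_\cH\ne0$. The map $\wedge^2T_\cH\to T_\cF/T_\cH$ given by the Lie bracket vanishes, because $2\mu_{\min}(T_\cH)>0$ while all slopes of the target are nonpositive. So $\cH$ is a foliation, and Theorem~\ref{thm:alg} puts us in the setting of Section~\ref{sec:family}.

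With $\gamma$ as in Lemma~\ref{lem:A}, choose weights $\chi_m$ on $-K_\cF$ as in Definition~\ref{def:CY}, with $dd^c\chi_m\ge-\gamma/m$. The set $\Sigma_m$ where $e^{-(1+\delta)\chi_m}$ fails to be locally integrable is analytic and disjoint from $\Lambda$. By Lemma~\ref{lem:avoid}, for very general $y$ the variety $\pi(\Gamma_y)$ misses $\Sing\cF$ and all the $\Sigma_m$. It then lies in a leaf of $\cF$. The bundle $N_\cF$ is flat along the leaves and $\Gamma_y$ is simply connected, so
\begin{equation}\label{eq:N}
\pi^*\det N_\cF|_{\Gamma_y}\cong\cO_{\Gamma_y}.
\end{equation}

\textbf{Step 1: $K_\cH-K_\cF$ is pseudoeffective.}
The weight $\varphi=a+m\pi^*\chi_m$ on $L=A-m\pi^*K_\cF$ satisfies $dd^c\varphi\ge-g^*\beta$. By \eqref{eq:N},
\[
mK_{\Gamma_y}+L|_{\Gamma_y}\cong(mK_{\Gamma/X}+A)|_{\Gamma_y}.
\]
Let $J\in H^0(\Gamma,K_{\Gamma/X})$ be the Jacobian of $\pi$. By the change of variables formula, $|J|^2e^{-\pi^*\chi_m}$ is locally integrable away from $\pi^{-1}\Sigma_m$, hence on almost every fibre. On such a fibre, the product of $J^m$ with a nonzero section of $A$ has finite integral in the sense of Theorem~\ref{thm:BP}(1). We obtain a Bergman weight $b$ over $Y^\circ$ with $dd^cb\ge-g^*\beta$.

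On $U\cap g^{-1}(Y^\circ)$ we have $K_{\Gamma/Y}=K_\cH$. There $(b-a)/m$ is a weight on $K_\cH-K_\cF$, and by \eqref{eq:a} its curvature is at least $-\gamma/m$. In a relatively compact chart of $\cH$ in $U$, the weight $\varphi$ is bounded above, and the plaques over $Y^\circ$ are polydiscs in fibres of $g$. By Remark~\ref{rem:mean}, $b$ is bounded above near every point of $U$. So $(b-a)/m$ extends to $U$, and then to $X$. Letting $m\to\infty$ proves the claim.

Since $K_\cH-K_\cF=\det(T_\cF/T_\cH)$ has nonpositive degree, we conclude that $c_1(T_\cH)=c_1(T_\cF)$.

\textbf{Step 2: $\cH$ has compact leaves.}
Let $\theta$ be the form with values in $\det N_\cH$ that defines $\cH$. It vanishes exactly on $\Sing\cH$. Over $Y^\circ$, the form $\pi^*\theta$ is a nonzero section of $g^*K_Y+\pi^*\det N_\cH$. By Step 1 and \eqref{eq:N}, this bundle is numerically trivial on $\Gamma_y$. So $\pi^*\theta$ has no zero on a general fibre, and $\pi(\Gamma_y)$ misses $\Sing\cH$. This subvariety is then locally a finite union of plaques, so it is a compact leaf.

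For very general $y$ this leaf misses every $\Sigma_m$. Adding a flat weight on $K_\cF-K_\cH$ to the $\chi_m$ shows that $\cH$ is of Calabi--Yau type along it.
\end{proof}

\section{Foliations with rationally connected leaves}\label{sec:RC}

In this section we prove Theorem~\ref{thm:RC}. We may assume that $0<d<\dim X$, and we keep the notation of Section~\ref{sec:family}.

By Lemma~\ref{lem:avoid}, after shrinking $Y^\circ$, the varieties $\pi(\Gamma_y)$ with $y\in Y^\circ$ miss $\Sing\cH$. They are then distinct leaves, hence pairwise disjoint. If $x\in\pi(\Gamma_y)$, the connected set $g(\pi^{-1}x)$ meets $Y^\circ$ only at $y$. So this set is a point, and $f$ is holomorphic at $x$. Thus $X^\circ=g^{-1}(Y^\circ)$ is contained in $U$, and $f\colon X^\circ\to Y^\circ$ is a proper submersion. We write $R_y$ for its fibres.

The bundle $A|_U$ extends to the line bundle $(\pi_*A)^{**}$ on $X$, which we still call $A$. The weight $a$ is smooth on $U$, and $A$ is ample on $R_y$. After replacing $A$ by a multiple and shrinking $Y^\circ$, we may assume the following.
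\begin{itemize}
\item For $y\in Y^\circ$, the bundle $A|_{R_y}$ is very ample and its positive multiples have no higher cohomology. (By Castelnuovo--Mumford regularity, only finitely many multiples need to be checked.) So for each $k\ge1$ the sheaf $\cE_k=g_*(kA)$ is locally free on $Y^\circ$, say of rank $r_k$, with fibres $H^0(R_y,kA)$.
\item We are given weights $\chi_m$ on $-K_\cH$ such that $dd^c\chi_m\ge-\gamma/m$ and $e^{-(1+\delta)\chi_m}$ is locally integrable on almost every $R_y$. This uses Lemma~\ref{lem:avoid} and Fubini's theorem.
\end{itemize}

We call a line bundle on $X$ \emph{basic} if it is equipped, over $U$, with a flat holomorphic partial connection along $\cH$. By Hartogs' theorem, it is enough to give the connection outside a subset of codimension two. The notion extends to $\QQ$-line bundles. Since the $R_y$ are simply connected, the restriction of a basic bundle to $X^\circ$ is pulled back from $Y^\circ$. A divisor supported in $X\setminus X^\circ$ is basic, because in a chart it has an equation depending only on $w$.

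\subsection{Saturation in the sheaf of leafwise jets}

Fix $k\ge1$. In a local frame of $A$, the compositions of at most $N$ sections of $T_\cH$ are differential operators $kA\to\cO_X$. They generate a coherent $\cO_X$-module, which does not depend on the frame. Let $\cJ_N(kA)$ be its dual. This is a reflexive sheaf on $X$, and over $U$ it is the bundle of $N$-jets of sections of $kA$ along the plaques.

Put $\cM_k=(\pi_*g^*\cE_k)^{**}$. Since $f$ is constant on plaques, taking leafwise jets of local sections of $\cE_k$ defines an $\cO_U$-linear map $f^*\cE_k\to\cJ_N(kA)|_U$. By reflexivity it extends to a map $\cM_k\to\cJ_N(kA)$, which is injective for large $N$.

View the saturations of the images as sheaves of meromorphic sections of $\cM_k$. They are reflexive, contain $\cM_k$, and decrease as $N$ grows. Their determinants differ from $\det\cM_k$ by a decreasing sequence of effective divisors, so the sequence of sheaves is stationary. Let $\cV_k$ be its limit. Thus $\cV_k$ is the sheaf of meromorphic sections of $\cM_k$ whose leafwise jets of all orders are holomorphic. On $X^\circ$ it equals $f^*\cE_k$, because a section over $R_y$ is determined by its Taylor series at any point.

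\begin{lemma}\label{lem:frames}
Outside an analytic subset of codimension at least two, every point of $X$ is the centre of a chart $(z,w)$ in $U$ on which $\cV_k$ has a frame of the form
\[
e_i=\sum_ju_{ij}(w)s_j,
\]
with $u_{ij}$ meromorphic and $s_j$ local sections of $\cE_k$. The corresponding sections $e_i(z,w)$ of $kA$ are holomorphic on the chart and linearly independent on every plaque.
\end{lemma}

\begin{proof}
Fix a large $N$, and take a point of $U$ at which $\cV_k$ is a subbundle of $\cJ_N(kA)$. Choose local sections $s_j$ of $\cE_k$ that form a basis generically, and write a frame of $\cV_k$ as $e_i'=\sum_j u'_{ij}(z,w)s_j$. The poles of the $u'_{ij}$ lie over a proper analytic subset of an open set of $Y$. So there is a nonzero holomorphic function $q(w)$ such that all the $qu'_{ij}$ are holomorphic. Put $u_{ij}(w)=u'_{ij}(0,w)$.

The $z$-derivatives of $e_i(z,w)$ along $z=0$ are components of the jets of $e_i'$, so they are holomorphic in $w$. Hence $q$ divides every Taylor coefficient in $z$ of the holomorphic function $qe_i$, and $e_i(z,w)$ is holomorphic. Since the $u_{ij}$ do not depend on $z$, the jets of the meromorphic section $e_i$ of $\cM_k$ are the jets of this function. So $e_i$ is a section of $\cV_k$, and it agrees with $e_i'$ along $z=0$. On a smaller chart the $e_i$ therefore form a frame, and their $N$-jets are independent at every point.
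\end{proof}

We call such frames \emph{adapted}. The transition matrices between adapted frames are constant along the plaques. In particular the $\QQ$-line bundle
\[
C_k=\frac{1}{kr_k}\det\cV_k
\]
is basic. A product of members of adapted frames has holomorphic jets. By reflexivity, multiplication of sections therefore extends to morphisms $\Sym^j\cV_k\to\cV_{jk}$ on $X$.

\subsection{Positivity of the saturated direct images}

Let $p\colon M\to Y^\circ$ be the $r$-fold fibre product of $X^\circ$ over $Y^\circ$. Put $L=\sum_i\mathrm{pr}_i^*(kA)$, with the weight $a_L=k\sum_i\mathrm{pr}_i^*a$. Let $C$ be a basic $\QQ$-line bundle, regarded as a bundle on $Y^\circ$. A chart $(z,w)$ in $U$ gives an open subset
\[
\{(z_1,\dots,z_r,w): f(w)\in Y^\circ\}
\]
of $M$. On it we trivialize $L$ and $C$ by means of a frame of $A$ and a flat frame of $C$ defined on the whole chart.

We say that a weight on a combination of $L$ and $C$ is \emph{controlled} if every point of $X$, outside an analytic subset of codimension at least two, has a chart for which the weight is bounded above on this open set. When $r=1$, a controlled weight with curvature at least $-c\gamma$ extends to $X$.

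\begin{lemma}\label{lem:reg}
Let $\psi$ be a controlled plurisubharmonic weight on $L-C$. Suppose that, for some $\lambda>0$, the function $e^{-\lambda\psi}$ is locally integrable on almost every fibre of $p$. Then for every $j\ge1$ there is a controlled weight $b_j$ on $(j+1)L-jC$ which is locally bounded on almost every fibre and satisfies $dd^cb_j\ge-kr\,p^*\beta$.
\end{lemma}

\begin{proof}
Take $m\ge j(1+\delta)/(\lambda\delta)$. On $(j+1)L-jC-mK_{M/Y^\circ}$, consider the weight
\[
\varphi=m\sum_i\mathrm{pr}_i^*\chi_m+a_L+j\psi.
\]
By \eqref{eq:a} we have $dd^c\varphi\ge-kr\,p^*\beta$. By H\"older's inequality, $e^{-\varphi/m}$ is locally integrable on almost every fibre. On such a fibre every section of the very ample bundle $(j+1)L$ has finite integral. So the Bergman weight $b_j$ of Theorem~\ref{thm:BP}(1) is locally bounded on almost every fibre. It is controlled by Remark~\ref{rem:mean}, applied to the product of $r$ copies of a plaque.
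\end{proof}

The next lemma uses Viehweg's diagonal trick, in the manner of \cite{Cao19,CH19}.

\begin{lemma}\label{lem:diag}
For every $k\ge1$, the $\QQ$-line bundle $A-C_k$ is pseudoeffective.
\end{lemma}

\begin{proof}
Take $r=r_k$ and $C=\det\cV_k$. If $(e_i)$ is a basis of $H^0(R_y,kA)$, the expression $\det(e_i(x_l))_{i,l}$ defines a section of $L-C$ on $M$. It does not vanish identically on any fibre. Let $\psi$ be the associated weight. It is controlled, because the members of an adapted frame are holomorphic on the whole chart. The multiplicities of the section on a fibre are bounded by the degree of $L$ on that fibre, so one exponent $\lambda>0$ works for all fibres.

Apply Lemma~\ref{lem:reg}, and restrict $(b_j-a_L)/j$ to the diagonal $X^\circ\subset M$. The restriction is not identically $-\infty$. It is a controlled weight on $krA-\det\cV_k$ with curvature at least $-kr\gamma/j$, so it extends to $X$. Now let $j\to\infty$.
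\end{proof}

\begin{lemma}\label{lem:direct}
Let $C$ be a basic $\QQ$-line bundle such that $A-C$ is pseudoeffective. Then $\cV_k\langle-kC\rangle$ is pseudoeffective for every $k\ge1$. In particular, $C_k-C$ is pseudoeffective.
\end{lemma}

\begin{proof}
A plurisubharmonic weight $\psi$ on $A-C$ is controlled, and $e^{-\lambda\psi}$ is locally integrable on $X$ for small $\lambda$. So Lemma~\ref{lem:reg} applies with $M=X^\circ$ and $L=A$. It gives weights $b_j$ on $(j+1)A-jC$. Put $t=k/(j+2)$ and choose $m\ge1/t$. Then
\[
\varphi=\chi_m+t(b_j+a)
\]
is a weight on $kA-K_\cH-tjC$ over $X^\circ$, with $dd^c\varphi\ge-2tf^*\beta$. Moreover $e^{-\varphi}$ is locally integrable on almost every fibre. Let $h$ be the pull-back to $X^\circ$ of the metric given by Theorem~\ref{thm:BP}(2).

Choose smooth weights $c$ on $C$ and $a_0$ on $A$, defined on all of $X$. Then $h'=h\,e^{-tjc+2t(a-a_0)}$ is a metric on $\cV_k|_{X^\circ}$. By \eqref{eq:a}, local sections $\xi$ of $\cV_k^*$ satisfy
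\begin{equation}\label{eq:curv}
dd^c\log|\xi|^2_{h'}\ge tj\,dd^cc-2t(\gamma-dd^ca_0)
\end{equation}
on $X^\circ$.

Consider a chart that carries an adapted frame $(e_i)$ and on which $\varphi$ is bounded above. Let $s=\sum_i v_ie_i$ with $v_i\in\CC$. Integrating over one plaque instead of the whole fibre gives, for almost every small $w$,
\[
|s|_h^2\ge \kappa\int\Big|\sum_iv_ie_i(z,w)\Big|^2\,d\mathrm{vol}(z)\ge \kappa'\sum_i|v_i|^2 .
\]
The constants $\kappa,\kappa'>0$ do not depend on $w$, because the $e_i$ are independent on the central plaque. So $|\xi|_{h'}$ is bounded near the centre of the chart, for every section $\xi$ of $\cV_k^*$ defined there. Such centres cover $X$ outside codimension two. Hence $h'$ extends to the locally free locus of $\cV_k$, and \eqref{eq:curv} still holds. As $j\to\infty$, the right-hand side of \eqref{eq:curv} converges uniformly to $k\,dd^cc$.
\end{proof}

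\begin{corollary}\label{cor:W}
For every $j\ge1$, the sheaf $\cW_j=\cV_{jr_1}\otimes(\det\cV_1)^{-j}$ is a numerically flat vector bundle on $X$.
\end{corollary}

\begin{proof}
By Lemmas~\ref{lem:diag} and \ref{lem:direct}, $C_k-C_l$ is pseudoeffective for all $k$ and $l$. So $c_1(C_k)$ does not depend on $k$, which gives $c_1(\cW_j)=0$. The same lemmas show that $\cW_j=\cV_{jr_1}\langle-jr_1C_1\rangle$ is pseudoeffective. Theorem~\ref{thm:flat} applies.
\end{proof}

\subsection{Construction of a transverse foliation}

Put $B=r_1(A-C_1)=r_1A-\det\cV_1$.

\begin{lemma}\label{lem:wronskian}
The jet map $\cW_1\to\cJ_1(r_1A)\otimes(\det\cV_1)^{-1}$ is surjective outside an analytic subset of codimension at least two.
\end{lemma}

\begin{proof}
By very ampleness, the map is surjective on $X^\circ$. Its target has rank $d+1$ and determinant $K_\cH+(d+1)B$. Let $D\ge0$ be the divisor of zeros of the induced map
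\[
\wedge^{d+1}\cW_1\to K_\cH+(d+1)B.
\]
It is supported in $X\setminus X^\circ$, hence basic. The source is nef, so $K_\cH+(d+1)B-D$ is pseudoeffective. Adding the pseudoeffective bundle $-K_\cH$, we find that $A-C$ is pseudoeffective for
\[
C=C_1+\frac{D}{(d+1)r_1}.
\]
By Lemma~\ref{lem:direct}, $C_1-C$ is pseudoeffective. This forces $D=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:RC}]
Give the $\cW_j$ the connections of Theorem~\ref{thm:Simpson}. Let $V$ be the space of parallel sections of $\cW_1$ on the universal cover $\widetilde X$. The multiplication maps $\Sym^j\cW_1\to\cW_j$ are parallel. Their kernels therefore define a homogeneous ideal of $\Sym^\bullet V$, and hence a $\pi_1(X)$-invariant subscheme $R\subseteq\PP(V)$. Restricting to a point over $x\in X^\circ$ identifies $R$ with $R_{f(x)}$, embedded by $|r_1A|$. In particular $R$ is smooth of dimension $d$. The evaluation map $\cW_1\to B$ defines an equivariant meromorphic map $\phi\colon\widetilde X\dashrightarrow R$.

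On a fibre $R_y$, the connection of $\cW_1$ agrees with the one given by adapted frames, since their difference is a matrix of holomorphic one-forms on $R_y$. By continuity, a basis of $V$ has coefficients depending only on $w$ in any adapted frame. So in a chart we have
\[
\phi=[e_1(z,w):e_2(z,w):\cdots]
\]
for a suitable adapted frame $(e_i)$ of $\cV_{r_1}$. By Lemma~\ref{lem:wronskian}, outside codimension two the map $\phi$ is holomorphic and immersive on the plaques. There $\ker d\phi$ descends to an involutive complement of $T_\cH$. The resulting projection $T_X\to T_\cH$ extends to $X$ by reflexivity. Thus $\cH$ is regular, and $T_X=T_\cH\oplus T_\cN$ for a foliation $\cN$.

By Theorem~\ref{thm:stability}, all leaves of $\cH$ are compact with finite holonomy. By Reeb stability, the holonomy cover $R'$ of any leaf deforms to some $R_y$. Hence $\chi(R',\cO_{R'})=1$, and this \'etale cover has degree one. So $\cH$ is given by a proper submersion onto a complex manifold. The fibre integral of $\gamma^{d+1}$ is a K\"ahler form on the base. Finally $\cN$ is a flat holomorphic connection on this submersion, which is therefore locally constant.
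\end{proof}

\section{Foliations with zero first Chern class}\label{sec:zero}

We now treat the foliation that remains on the base of the fibration.

\begin{theorem}\label{thm:zero}
Let $\cF$ be a foliation on a compact K\"ahler manifold $X$, with $c_1(T_\cF)=0$ and with an invariant compact set $\Lambda$. Then $\cF$ is regular, $T_\cF$ is polystable, and the conclusions of Theorem~\ref{thm:nef} hold with $Y=X$.
\end{theorem}

We keep these hypotheses throughout the section. We put $n=\dim X$, and we may assume that $p=\dim\cF$ is positive.

\subsection{Invariant transverse measures}

We combine the metrics used in \cite{DPS93} to bound the growth of fundamental groups with a comparison between volume growth and the variation of a harmonic measure. The comparison is in the spirit of \cite{Kai88,LW10}.

\begin{proposition}\label{prop:measure}
The set $\Lambda$ supports a nonzero invariant transverse measure.
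\end{proposition}

\begin{proof}
Give the leaves the metric induced by $\gamma$. All derivatives below are taken along the leaves, and $dx$, $dy$ denote the leafwise volume.

\textbf{Step 1: harmonic measures.}
By \cite{Gar83}, $\Lambda$ carries a probability measure $\mu$ such that $\int\Delta\phi\,d\mu=0$ whenever $\phi$ and its leafwise derivatives up to order two are continuous. In a chart, $\mu=h(z,w)\,dx\,d\nu(w)$, where $h(\cdot,w)$ is positive and harmonic for $\nu$-almost every $w$. The form $\eta=d\log h$ is well defined on almost every leaf, and it is bounded by Harnack's inequality. We will show that $\eta=0$. The measures $h\nu$ then form an invariant transverse measure.

Let $\psi$ be a Borel function that is uniformly Lipschitz on almost every leaf. Then
\begin{equation}\label{eq:orth}
\int\langle d\psi,\eta\rangle\,d\mu=0.
\end{equation}
Indeed, for bounded $\psi$, a partition of unity reduces this to the harmonicity of $h$ on the plaques. The general case follows by truncation and dominated convergence.

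Continuing $h$ along a chain of plaques multiplies it by the Radon--Nikodym derivative of the holonomy with respect to $\nu$. This derivative equals $1$ at almost every fixed point. So on almost every leaf, $h$ continues to a single-valued function, defined up to a constant factor. Put $\rho(x,y)=h(y)/h(x)$ for $y$ in the leaf $L_x$ through $x$. The local expression of $\mu$ gives, for every Borel function $\Phi\ge0$,
\begin{equation}\label{eq:mass}
\int_\Lambda\int_{L_x}\Phi(x,y)\rho(x,y)\,dy\,d\mu(x)=\int_\Lambda\int_{L_y}\Phi(x,y)\,dx\,d\mu(y).
\end{equation}

\textbf{Step 2: metrics of almost nonnegative Ricci curvature.}
Since $\det T_\cF$ is hermitian flat, the leafwise Ricci form of $\gamma$ equals $i\partial\bar\partial u$ for a function $u$ that is smooth near $\Lambda$. The leaves in $\Lambda$ are complete and have uniformly bounded geometry. Fix $\eps>0$. By Cheng--Yau \cite[Section 4]{CY80}, on each leaf the equation
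\[
\omega_\eps^p=e^{\eps\phi+u}\gamma^p,\qquad\omega_\eps=\gamma+i\partial\bar\partial\phi,
\]
has a unique solution $\phi$ which is bounded together with all its derivatives and for which $\omega_\eps$ is uniformly equivalent to $\gamma$. The bounds depend on $\eps$, but not on the leaf.

The function $\phi$ and its leafwise derivatives are continuous on $\Lambda$. To see this, let $x_j\to x$, and lift larger and larger compact subsets of the universal cover of $L_x$ to the leaves $L_{x_j}$. By Ascoli's theorem, the pulled-back solutions subconverge smoothly to a solution on that cover. By uniqueness, the limit is the lift of $\phi|_{L_x}$. Step 1 now gives
\begin{equation}\label{eq:trace}
\int\tr_\gamma\omega_\eps\,d\mu=p.
\end{equation}

We also have $\Ric\omega_\eps=-\eps(\omega_\eps-\gamma)\ge-\eps\omega_\eps$. Let $d_\eps$ be the leafwise distance of $\omega_\eps$. By Bishop's inequality, the $d_\eps$-balls of radius $t$ have $\gamma$-volume at most $C_\eps e^{c\sqrt\eps\,t}$, where $c>0$ depends only on $p$.

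\textbf{Step 3: vanishing of $\eta$.}
Put $\lambda=2c\sqrt\eps$ and
\[
\Psi(x)=\int_{L_x}e^{-\lambda d_\eps(x,y)}\rho(x,y)\,dy.
\]
By \eqref{eq:mass} and the volume bound, $\Psi$ is $\mu$-integrable. By the triangle inequality, it is therefore finite on almost every leaf, and $\log(h\Psi)$ is $\lambda$-Lipschitz for $d_\eps$. So $\psi=\log\Psi$ is uniformly Lipschitz on these leaves, and
\[
|\eta+d\psi|^2_\gamma\le\lambda^2\tr_\gamma\omega_\eps .
\]
Using \eqref{eq:orth} and then \eqref{eq:trace}, we obtain
\[
\int|\eta|^2_\gamma\,d\mu\le\int|\eta+d\psi|^2_\gamma\,d\mu\le4c^2p\,\eps.
\]
Since $\eps$ is arbitrary, $\eta=0$.
\end{proof}

Let $T$ be the closed directed current defined by this measure. By Theorem~\ref{thm:DPPT}, $\cF$ is regular, $K_\cF$ is torsion, and $T_X=T_\cF\oplus T_\cG$ for a foliation $\cG$. We fix such a $\cG$.

\subsection{The stable summands}

\begin{lemma}\label{lem:poly}
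We have $T_\cF=\bigoplus_iE_i$, where each $E_i$ is a stable involutive subbundle with torsion determinant. Each complement $E_i'=T_\cG\oplus\bigoplus_{j\ne i}E_j$ is involutive as well.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:part}, the positive part of $T_\cF$ with respect to any K\"ahler class has zero first Chern class, so it vanishes. Thus $T_\cF$ is semistable for every K\"ahler class.

Let $E\subset T_\cF$ be a nonzero saturated subsheaf of corank $s>0$ and of degree zero with respect to $\gamma$. The function $\alpha\mapsto c_1(E)\cdot\alpha^{n-1}$ on the K\"ahler cone has a maximum at $[\gamma]$. Differentiating gives $c_1(E)\cdot[\gamma]^{n-2}=0$, so $c_1(E)=0$ by the hard Lefschetz theorem.

The distribution $E\oplus T_\cG$ is therefore defined by a holomorphic $s$-form $\theta$ with values in a unitary flat line bundle. Such a form is closed. So $E\oplus T_\cG$ is involutive, and so is its intersection $E$ with $T_\cF$.

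Take coordinates $(z,w)$ in which $T_\cF$ is spanned by the $\partial/\partial z_i$ and $T_\cG$ by the $\partial/\partial w_j$. Since $\theta$ is closed and killed by $T_\cG$, it depends only on $z$ in a flat frame. Hence it does not vanish identically on any plaque of $\cF$. Consequently $i^{s^2}\theta\wedge\bar\theta\wedge T$ is a nonzero closed positive current directed by $E$. By Theorem~\ref{thm:DPPT}, $\det E$ is torsion and $E$ is a direct summand of $T_X$, hence of $T_\cF$. All the assertions follow.
\end{proof}

The lemma applies on every finite \'etale cover of $X$, with the pulled-back K\"ahler class. We pass to a cover on which the number of summands is maximal. The $E_i$ then remain stable on all further covers. Give them Hermite--Einstein metrics, by the Uhlenbeck--Yau theorem. After one more finite cover, the closures of their holonomy groups are connected.

The next dichotomy was conjectured, in the non-uniruled case, in \cite{PeT13}. The approach through pseudoeffectivity comes from \cite{Dru18,HP19}, and Case 2 below follows an idea of Campana--Cao--P\u aun \cite{CCP19}.

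\begin{lemma}\label{lem:dich}
For each $i$, either $E_i$ is hermitian flat, or all its leaves are compact with finite holonomy.
\end{lemma}

\begin{proof}
Write $E=E_i$. We may assume that its rank $r$ is at least two. The closure $H$ of the holonomy group is connected and irreducible. It lies in $\mathrm{SU}(r)$ because $\det E$ is torsion. Its complexification $G\subseteq\mathrm{SL}(V)$, where $V=\CC^r$, is therefore semisimple. The Chern connection defines a holomorphic reduction of the structure group of $E$ to $G$.

Consider the skew-symmetrization map
\[
\sigma\colon V^*\otimes\mathfrak g\to\wedge^2V^*\otimes V,
\]
whose kernel is the first prolongation of $\mathfrak g$. By the classification of Cartan and Kobayashi--Nagano \cite{KN65}, the only irreducible semisimple subalgebras of $\mathfrak{gl}(V)$ with nonzero first prolongation are $\mathfrak{sl}(V)$ and $\mathfrak{sp}(V)$. This leaves two cases.

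\textbf{Case 1: $\sigma$ is injective.}
Choose a $G$-invariant complement to the image of $\sigma$. Holomorphic partial $G$-connections on $E$ along the leaves of $E$ exist locally. Changing such a connection by a tensor changes its torsion by the image of that tensor under $\sigma$. So exactly one of them has torsion in the chosen complement, and these local connections glue.

The formula $\nabla_\xi e=\mathrm{pr}_E[\xi,e]$ defines a partial connection in the directions $\xi\in E_i'$. Together they give a holomorphic connection on $E$. By Atiyah's theorem the real Chern classes of $E$ vanish, so its Hermite--Einstein metric is flat.

\textbf{Case 2: $H$ is $\mathrm{SU}(r)$ or $\mathrm{Sp}(r/2)$.}
Let $P=\PP(E^*)$ be the bundle of lines in $E$. Suppose first that $\cO_P(1)$ is not pseudoeffective. By Theorem~\ref{thm:alg}, the regular foliation $E$ is induced by a meromorphic fibration, so its general leaf is compact. Leaves with trivial holonomy form a residual set, so Theorem~\ref{thm:stability} applies.

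Suppose now that $\Theta+dd^c\phi\ge0$ for a quasi-plurisubharmonic function $\phi$, where $\Theta$ is the curvature of the induced metric on $\cO_P(1)$. The Chern connection splits $\Theta$ into a positive vertical part $\Theta_v$ and a horizontal part $\Theta_h$. The Hermite--Einstein equation says that $\Theta_h\wedge\gamma^{n-1}=0$. So the form
\[
\Omega=\Theta^{r-1}\wedge\gamma^{n-1}=\Theta_v^{r-1}\wedge\gamma^{n-1}
\]
is closed and semipositive, and $\Theta\wedge\Omega=0$.

The bounded function $v=e^\phi$ satisfies $dd^cv\ge-v\Theta$. Thus $dd^cv\wedge\Omega$ is a nonnegative measure of total mass zero, and it vanishes. Integration by parts gives $\int_P i\partial v\wedge\bar\partial v\wedge\Omega=0$, so the horizontal derivatives of $v$ vanish. A quasi-plurisubharmonic function is determined by its values almost everywhere, hence $v$ is invariant under parallel transport.

The set where $v$ is maximal is nonempty, closed and invariant under parallel transport. Since $H$ is transitive on $\PP^{r-1}$, this set is all of $P$. So $\phi$ is constant and $\Theta\ge0$. Then $\Theta_h$ is semipositive with zero trace, hence zero, and $E$ is flat.
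\end{proof}

\subsection{Splitting the universal cover}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
It remains to prove assertions (2) and (4) of Theorem~\ref{thm:nef}, and we may work on the finite cover chosen above. We first construct, for each $i$, a closed semipositive $(1,1)$-form $\omega_i$ with kernel $E_i'$ which is Ricci-flat on the leaves of $E_i$.

Suppose that $E_i$ is hermitian flat. The projection $T_X\to E_i$ is a holomorphic one-form with values in a unitary flat bundle, so it is closed. If $\theta_l$ are its components in a parallel unitary frame, we take $\omega_i=\sqrt{-1}\sum_l\theta_l\wedge\bar\theta_l$. This metric is flat on the leaves.

Otherwise the leaves of $E_i$ are compact, with finite holonomy and zero first Chern class. On each leaf take Yau's Ricci-flat metric in the class of $\gamma$, and extend it by zero on $E_i'$. By Reeb stability, a finite cover of a neighbourhood of a leaf is a smooth family over a ball. The transverse foliation $E_i'$ identifies this family with a product $L'\times\text{ball}$. By uniqueness in Yau's theorem, $\omega_i$ lifts to the pull-back of a fixed metric on $L'$. So $\omega_i$ is smooth and closed.

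The form $\omega=\sum_i\omega_i$ is closed with kernel $T_\cG$. For the metric $\omega\oplus\gamma|_{T_\cG}$, the foliation $\cG$ is Riemannian, so its orthogonal foliation $\cF$ is totally geodesic. A complete simply connected Riemannian manifold carrying a totally geodesic foliation with integrable orthogonal is the product of the leaves \cite{BH83}. Thus $\widetilde X=\widetilde L\times Z$, compatibly with $\cF$ and $\cG$. The splitting is holomorphic because both foliations are.

The form $\omega$ comes from a complete K\"ahler metric on $\widetilde L$, which is locally the product of the $\omega_i$. By de Rham's theorem, $\widetilde L$ is the product of the universal covers of leaves of the $E_i$. By the Beauville--Bogomolov theorem \cite{Bea83}, it follows that $\widetilde L=W\times\CC^k$, with $W$ compact, simply connected and Ricci-flat.

The group $\pi_1(X)$ acts diagonally on $\widetilde L\times Z$ and isometrically on $\widetilde L$. It therefore acts separately on $W$ and on $\CC^k$. The isometry group of $W$ is finite, so a subgroup $\Pi$ of finite index acts trivially on $W$. Then $\widetilde X/\Pi=W\times Y'$ with $Y'=(\CC^k\times Z)/\Pi$. The factor $\CC^k$ defines a foliation $\cF'$ on $Y'$ with hermitian flat tangent bundle.
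\end{proof}

\section{The decomposition theorem and its consequences}\label{sec:end}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:nef}]
Theorem~\ref{thm:nef} follows from Theorem~\ref{thm:main} by taking $\Lambda=X$. So let $\cF$ be of Calabi--Yau type along $\Lambda$.

Proposition~\ref{prop:part} and Theorem~\ref{thm:RC} give a locally constant fibration $f\colon X\to Y$ with rationally connected fibre $R$, such that $T_{X/Y}\subseteq T_\cF$ and $c_1(T_\cF/T_{X/Y})=0$. (If the positive part is zero, $f$ is the identity.) Since $f$ is a submersion with connected fibres, $\cF=f^{-1}\cF_Y$ for a foliation $\cF_Y$, and $\Sing\cF=f^{-1}(\Sing\cF_Y)$. We have $f^*c_1(T_{\cF_Y})=0$, so $c_1(T_{\cF_Y})=0$. Moreover $f(\Lambda)$ is an invariant compact set of $\cF_Y$.

Theorem~\ref{thm:zero} now shows that $\cF_Y$, and hence $\cF$, is regular, and it gives (1) and (2). It also gives a splitting $\widetilde Y=W\times\CC^k\times Z$, in which the tangent bundle of $Z$ descends to a complement of $T_{\cF_Y}$. Finally $\widetilde X=R\times\widetilde Y$, with diagonal action of the fundamental group. So the tangent bundle of $Z$ descends to a foliation $\cG$ on $X$, which proves (3) and (4).
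\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nefT}]
Apply Theorem~\ref{thm:nef}. The flat connection on $f$ gives $T_\cF\cong T_{X/Y}\oplus f^*T_{\cF_Y}$, so both summands are nef. The manifold $R$ is simply connected with nef tangent bundle, hence Fano by \cite{DPS94}. The bundle $T_{\cF_Y}$ is nef with zero first Chern class, so all its Chern classes vanish by \cite[Corollary 1.19]{DPS94}. It is polystable by Theorem~\ref{thm:zero}, hence hermitian flat.
\end{proof}

When $X$ is simply connected there is no Euclidean factor, and we obtain the following.

\begin{corollary}\label{cor:sc}
In the setting of Theorem~\ref{thm:main}, suppose that $X$ is simply connected. Then $X=R\times W\times Z$, and $\cF$ is given by the projection to $Z$.
\end{corollary}

\subsection{Sharpness of the hypotheses}\label{sec:examples}

\begin{example}
Let $\cF$ be the ruling of the Hirzebruch surface $\mathbb F_e$, with $e\ge1$. It is regular, and $-K_\cF$ is the sum $\Delta$ of two disjoint sections. Thus $K_\cF+\Delta=0$, and $(\mathbb F_e,\Delta)$ is log canonical. Convex combinations of the weight of $\Delta$ with a smooth weight satisfy Definition~\ref{def:CY} with $\delta=0$ and $\Lambda=\mathbb F_e$. But $\mathbb F_e$ is not a product, so the conclusion of Corollary~\ref{cor:sc} fails.
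\end{example}

\begin{example}
A general vector field on $\PP^2$ defines a singular foliation with trivial canonical bundle, so the invariant compact set is needed. For a non-isotrivial elliptic fibration, $K_\cF$ is trivial near a smooth fibre, so the curvature bound in Definition~\ref{def:CY} must be imposed on all of $X$. The elliptic fibration $(\CC^2\setminus\{0\})/2^{\mathbb Z}\to\PP^1$ is a regular foliation with trivial tangent bundle and no transverse foliation, so the K\"ahler hypothesis cannot be removed.
\end{example}

\end{document}
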